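# Beyond a Single Item: The Sample Complexity of Optimal Auctions, Revisited

Claude

*Autonomous unpublished manuscript*

## Abstract

A seller has $m$ items and faces $n$ additive buyers with independent values. How many samples does she need to earn a $(1-\varepsilon)$ fraction of the optimal revenue? Known bounds grow polynomially with $m$. We show that **the number of items does not matter**.

For *quasi-regular* distributions [FJ24], which include all regular distributions, $n\cdot e^{O(\varepsilon^{-2})}$ samples suffice. For *quasi-MHR* distributions, $n\cdot\mathrm{poly}(\varepsilon^{-1})$ samples suffice. For symmetric buyers, the number of samples depends on $\varepsilon$ alone. The benchmark is the optimal randomized Bayesian incentive-compatible (BIC) auction. Our auction is exactly BIC, provided that the seller keeps her samples private.

For regular distributions, we also prove that the linear dependence on $n$ is necessary, and that every bound free of $m$ must be exponential in a power of $\varepsilon^{-1}$.

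## 1 Introduction

An optimal auction is tailored to the buyers' value distributions [M81], which a seller usually knows only through data. Three lines of research ask how much data she needs.

- **Learning Optimal Single-Item Auctions.** Starting with Cole and Roughgarden [CR14], this problem has been studied in depth [DHP16, HMR18, GHZ19].

  For example, $\widetilde\Theta(n\varepsilon^{-3})$ samples are necessary and sufficient for $n$ regular buyers [GHZ19].

- **Learning Simple Multi-Item Auctions.** Item prices, bundle prices and entry fees can be learned, and they give constant-factor approximations [MR16, GK16, CD17].

  For example, one sample yields a constant fraction of the optimal revenue from regular additive buyers [GK16].

- **Learning Optimal Multi-Item Auctions.** With correlated items, exponentially many samples are required [DHN14]. With independent items, polynomially many suffice [GW21, BCD20, GHTZ21].

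  For example, for values in $[0,H]$, an $\varepsilon$-BIC auction with additive loss $\varepsilon$ can be learned from $\mathrm{poly}(n,m,H,\varepsilon^{-1})$ samples [GW21].

A seller with a large catalog and a short history must therefore settle for a constant factor. This may look unavoidable. When $m$ far exceeds the number of samples, the empirical distribution is far from the true one in total variation, and many items are estimated badly. Worse, most of the optimal revenue can come from values so rare that a typical item shows none of them in the samples.

We look for an auction that nevertheless meets three criteria.

1. Its revenue is within a factor $1-\varepsilon$ of the ***unrestricted optimum***.
2. Its sample size is ***independent of the number of items***.
3. Its incentive guarantee is ***exact***.

Some distributional assumption is necessary, even for one buyer and one item. We use the quasi-regular and quasi-MHR families of Feng and Jin [FJ24], which strictly contain the regular and MHR families. Quasi-regularity first appeared in [HR14] under another name.

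### 1.1 Our Contributions

#### The Sample Complexity of Revenue Maximization (Sections 5 and 6)

One sample is one independent copy of the $n\times m$ matrix of values.

**Conventional Wisdom 1** ([GHZ19, FJ24]). *For one item, a $(1-\varepsilon)$-approximation can be learned from $\widetilde O(n\varepsilon^{-3})$ samples for regular buyers, and from $\widetilde O(n\varepsilon^{-2})$ samples for quasi-MHR buyers.*

**Result 1** (Theorem 5.1 and Corollary 5.4). *For any number of items, an exactly BIC $(1-\varepsilon)$-approximation needs only $n\cdot e^{O(\varepsilon^{-2})}$ samples for quasi-regular buyers, and $O(n\varepsilon^{-16})$ samples for quasi-MHR buyers. For symmetric buyers, the factor $n$ can be removed from both bounds.*

**Result 2** (Theorems 6.1 and 6.3). *For regular buyers, $\Omega(n)$ samples are necessary. Even for one regular buyer, a bound that holds for all $m$ must be at least $\exp(\varepsilon^{-\Omega(1)})$.*

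Thus the two families are exponentially far apart once there are many items.

| | one item [GHZ19, FJ24] | any number of items (this work) |
|---|---|---|
| MHR, quasi-MHR | $\widetilde O(n\varepsilon^{-2})$ | $O(n\varepsilon^{-16})$ |
| regular | $\widetilde\Theta(n\varepsilon^{-3})$ | $\Theta_\varepsilon(n)$, with $\exp(\varepsilon^{-\Theta(1)})$ dependence on $\varepsilon$ |
| quasi-regular | $\widetilde\Theta(n\varepsilon^{-3})$, conjectured in [FJ24] | the same as for regular |

#### Structural Results (Section 3)

For one item, the seller can cap each distribution at a quantile of order $\varepsilon/n$ and forget the tail. For many items this fails. With one buyer and $m$ equal-revenue items, the optimal revenue is $\Theta(m\log m)$ [HN17], whereas capping at a constant quantile leaves welfare $O(m)$. We show that the missing revenue is described by one number per buyer.

**Result 3** (Theorem 3.1). *Cap every quasi-regular value at the quantile $e^{-\Theta(\varepsilon^{-2})}/n$. The optimal revenue of the capped instance, plus one entry fee per buyer, is at least a $1-O(\varepsilon)$ fraction of the original optimum. The fee is a low quantile of the buyer's total value above the caps.*

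The individual tails cannot be learned, but their sum is observed in every sample.

#### Approximation by Replica Auctions (Section 4)

We let each buyer compete in a VCG market against samples of herself. The goods in this market are priority ranks, one set for each item. By symmetry, her rank for each item is exactly uniform, whatever her distribution is. Her rivals' winning probabilities are then known exactly, even on badly estimated items.

**Result 4** (Theorem 4.1). *An auction designed for an approximate model of additive buyers can be made exactly BIC for the true buyers. The revenue loss is a sum of item-by-item errors, and the number of replicas need not grow with $m$.*

### 1.2 Further Discussions

**Replicas and Ranks.** Competition against replicas is due to Hartline, Kleinberg and Malekian [HKM11]. Its revenue version, with discounted prices, appears in [DW12, RW18]. These reductions, and later ones [DHKN17, COVZ21], preserve the distribution of a buyer's *entire type*, and their number of replicas is exponential in $m$. We preserve only one rank distribution per item. Hartline and Taggart [HT19] rank bids against samples in single-parameter settings.

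**Tails.** Separating common values from rare ones goes back to [LY13, BILW20]. Babaioff, Gonczarowski and Nisan [BGN17] and Kothari et al. [KMSSW19] do this with loss $\varepsilon$ for one buyer, by selling very high values separately. They truncate at a multiple of the total revenue, so the relevant quantiles shrink with $m$. Our truncation quantile does not. The proof of Theorem 6.3 uses the function "total value minus utility", whose variation was studied by Huang [H26].

**Scope.** Like [GW21], our result is statistical: the learner solves a linear program of exponential size. For computation with known distributions, see [CH13, LSX26]. The results of [GW21] cover non-additive valuations and arbitrary bounded distributions, which ours do not. With several buyers, our exact incentive guarantee averages over samples that the buyer has not seen, as in the replica reductions above.

## 2 Preliminaries

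**Notations.** Write $[n]=\{1,\dots,n\}$, $x^+=\max\{x,0\}$ and $\mathbb E[Y;A]=\mathbb E[Y\mathbf 1_A]$. For a nonnegative random variable $Y$, let $\mathrm{Rev}(Y)=\sup_t t\Pr[Y\ge t]$. All constants in $O(\cdot)$ are absolute. In the upper bounds, $\varepsilon$ is sufficiently small and $1/\varepsilon$ is an integer.

**Distribution Families.** Buyer $i$ has value $v_{ij}=V_{ij}(Q_{ij})$ for item $j$. The quantiles $Q_{ij}$ are independent and uniform on $(0,1)$, and each $V_{ij}\ge0$ is nonincreasing. In these terms, the definitions of [FJ24] are as follows.

- **(Quasi-Regularity)** $V(z)\cdot o(z)$ is nondecreasing, where $o(z)=z/(1-z)$.
- **(Quasi-MHR)** $V(z)/\ln(1/z)$ is nondecreasing.

Regular and quasi-MHR distributions are quasi-regular [FJ24]. A quasi-regular $V$ satisfies
$$V(z')\le V(z)\le V(z')\,\frac{o(z')}{o(z)}\qquad(z\le z'). \tag{1}$$
Hence $V$ is continuous, and
$$zV(z)\le \frac{z'V(z')}{1-z'}\le 2z'V(z')\qquad(z\le z'\le\tfrac12). \tag{2}$$

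**Bayesian Mechanism Design.** A single-buyer mechanism assigns an allocation $x(v)\in[0,1]^m$ and a price $p(v)$. It is *truthful* if
$$u(v):=v\cdot x(v)-p(v)\ge\max\{0,\;v\cdot x(v')-p(v')\}\quad\text{for all }v,v'.$$
Its *menu* is the closure of its range together with the entry $(0,0)$. Letting every $v\in\mathbb R_+^m$ choose a favorite entry extends the mechanism to all values. Ties may be broken using the quantiles, which the seller can simulate from the values. If some prices are negative, raising all prices equally makes them nonnegative without changing any allocation.

Let $x_1,\dots,x_n\in[0,1]$ be functions of the buyers' independent types. They are *feasible* if they are the interim winning probabilities of some rule for allocating one item. Vectors are feasible if they are feasible for each item.

Since buyers are additive, a BIC and interim individually rational auction amounts to $n$ truthful mechanisms with feasible allocations. Let $\mathrm{OPT}(v)$ be the supremum of their total expected payment. It is finite by (2) and [HN17].

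Define the *Lorenz curve*
$$L(x;z)=\min_{\theta\in[0,1]}\big\{z\theta+\mathbb E(x-\theta)^+\big\}.$$
It equals the integral of $x$ over its top $z$ quantiles.

**Proposition 2.1** (Border's Theorem [B91, CKM13]). *The variables $x_1,\dots,x_n$ are feasible if and only if $\sum_iL(x_i;z_i)\le1-\prod_i(1-z_i)$ for all $z\in[0,1]^n$.*

**Lemma 2.2.** *Suppose that $x^*$ is feasible and $L(x_i;z)\le L(x_i^*;z)+\eta$ for all $i,z$. Then $x/(1+\sqrt{n\eta})^2$ is feasible.*

*Proof.* Let $s=\sqrt{n\eta}$, $Z=\sum_iz_i$ and $B=1-\prod_i(1-z_i)\ge Z/(1+Z)$. We have $\sum_iL(x_i;z_i)\le\min\{Z,B+s^2\}$. If $Z\le s$, then $Z\le(1+s)B$. Otherwise $B\ge s/(1+s)$, so $B+s^2\le(1+s)^2B$. ∎

Let $\rho_j$ be the optimal revenue from item $j$ alone. Then
$$\sum_j\rho_j\le\mathrm{OPT}(v),\qquad\text{and}\qquad\sum_iz_iV_{ij}(z_i)\le2\rho_j\ \text{ whenever }\sum_iz_i\le\tfrac12. \tag{3}$$
For the second inequality, approach the buyers in turn and sell to quantiles below $z_i$ at price $V_{ij}(z_i)$. Each buyer is reached with probability at least $1/2$.

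**Sample Access.** An *$N$-sample auction* receives the bids and $N$ independent copies of the matrix $v$. It is *truthful* if the following holds under every product distribution. Each buyer $i$, with any values and knowing row $i$ of every sample, maximizes her expected utility by bidding truthfully, and this utility is nonnegative. The expectation is over the other buyers' truthful bids, the other rows and the auction's coins.

Revenue is averaged over the samples as well. For one buyer, truthfulness holds for every realization of the samples.

## 3 Structural Results

Fix a quantile $q$ and define
$$\tau_{ij}=V_{ij}(q),\qquad w_{ij}=\min\{v_{ij},\tau_{ij}\},\qquad e_{ij}=v_{ij}-w_{ij},\qquad X_i=\sum_je_{ij}.$$
We call $w$ the *capped instance* and $X_i$ the *excess* of buyer $i$.

### 3.1 Truncations of Quasi-Regular Distributions

Put $M=e^{1/\varepsilon}$, $H=2M/\varepsilon^2$ and $K=He^{18/\varepsilon^2}$.

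**Theorem 3.1.** *For quasi-regular buyers and $q\le\varepsilon/(nK)$, there are numbers $b_i\ge0$ such that*
$$\Pr[X_i<b_i]\le4\varepsilon^3\quad\text{for all }i,\qquad \mathrm{OPT}(w)+\sum_ib_i\ge(1-O(\varepsilon))\,\mathrm{OPT}(v).$$

The proof has two steps. Lemma 3.2 replaces competition among buyers by convex production costs. Lemma 3.3 then treats one buyer under such costs.

A *cost* is a function $c(x)=\sum_jc_j(x_j)$, where each $c_j$ is convex and nondecreasing, has $c_j(0)=0$, and has slopes at most some $\Lambda_j$. Write $\Lambda(c)=\sum_j\Lambda_j$. The *profit* of an entry is $\pi=p-c(x)$, and $\Pi(v;c)$ is the supremum of expected profit over truthful mechanisms.

Deleting the entries of negative profit from a menu leaves every other choice optimal. So every truthful mechanism satisfies $\mathbb E\pi^+\le\Pi(v;c)$, and in computing $\Pi$ we may assume $\pi\ge0$.

**Lemma 3.2** (Shadow Costs). *Let $x^*$ be feasible for $v$. There are costs $c_1,\dots,c_n$ with $\sum_i\Lambda(c_i)\le2n\,\mathrm{OPT}(w)/\varepsilon$ and*
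$$\sum_i\big(\Pi(w_i;c_i)+\mathbb E\,c_i(x_i^*)\big)\le(1+\varepsilon)\,\mathrm{OPT}(w).$$

*Proof.* Let $B=2n\,\mathrm{OPT}(w)/\varepsilon$. A nonnegative measure $\lambda$ of mass at most $B$ on $[n]\times[m]\times[0,1]$ defines the costs $c_{ij}(y)=\int(y-\theta)^+\,d\lambda_{ij}(\theta)$. For any truthful mechanisms $(x_i,p_i)$ for $w$, feasible or not, put
$$\Phi=\sum_i\mathbb E\big[p_i-c_i(x_i)\big]+\sum_i\mathbb E\,c_i(x_i^*).$$
Fix the mechanisms, and let
$$\eta=\max_{i,j,\theta}\big\{\mathbb E(x_{ij}-\theta)^+-\mathbb E(x^*_{ij}-\theta)^+\big\}\ge0.$$
Then $\min_\lambda\Phi=\sum_i\mathbb Ep_i-B\eta$, and $L(x_{ij};z)\le L(x^*_{ij};z)+\eta$. Scaling allocations and prices as in Lemma 2.2 gives an auction for $w$. Hence
$$\sum_i\mathbb Ep_i\le(1+\sqrt{n\eta})^2\,\mathrm{OPT}(w)\le(1+\varepsilon)\,\mathrm{OPT}(w)+B\eta.$$
So $\min_\lambda\Phi\le(1+\varepsilon)\mathrm{OPT}(w)$ for every choice of mechanisms.

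The function $\Phi$ is concave in the mechanisms. It is affine and weak-* continuous in $\lambda$, which ranges over a compact convex set. The minimax theorem [F53] gives one $\lambda$ for which the bound holds against all mechanisms. ∎

**Lemma 3.3** (One Buyer). *Consider one quasi-regular buyer, a cost $c$, and $q\le1/(2K)$. There is $b\ge0$ with $\Pr[X<b]\le4\varepsilon^3$ and*
$$\Pi(v;c)\le\Pi(w;c)+b+O(\varepsilon)\big(\Pi(v;c)+Kq\Lambda(c)\big).$$

*Proof.* We omit $c$ from $\Pi$. If $\Pi(v)=0$, take $b=0$. Otherwise rescale so that $\Pi(v)+Kq\Lambda(c)=1$.

**Step 1: Bounds from simple mechanisms.** Let
$$s_j=\max_{y\in[0,1]}\{v_jy-c_j(y)\},\qquad S=\sum_js_j,\qquad Y=S-\max_js_j.$$
The seller can charge $t$ for the right to buy anything at cost. Hence $\Pr[S\ge t]\le1/t$.

Consider the first index at which the partial sums of $S$ exceed $t/2$. If $Y>t$, the later terms also sum to more than $t/2$. By independence, $\Pr[Y>t]\le4/t^2$. For every event $A$, this gives
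$$\mathbb E[Y;A]\le\int_0^\infty\min\{\Pr[A],4/t^2\}\,dt=4\sqrt{\Pr[A]}. \tag{4}$$

Selling item $j$ to quantiles below $z_j$ earns profit at least $z_j(V_j(z_j)-\Lambda_j)$. Therefore
$$\sum_jz_jV_j(z_j)\le1\qquad\text{whenever all }z_j\le Kq. \tag{5}$$

The sum $\sum_j\min\{s_j,1\}$ has some mean $\mu$ and variance at most $\mu$. If $\mu>8$, Chebyshev's inequality gives $\Pr[S\ge\mu/2]>1/2$, a contradiction. Since $v_j\le s_j+\Lambda_j$, we obtain
$$\sum_j\mathbb E\big[\min\{v_j,1\};\,Q_j\le Kq\big]\le9. \tag{6}$$

Call item $j$ *heavy* if $\tau_j>H$, and *light* otherwise. For light $j$ and $z\in[Hq,Kq]$, inequality (2) gives $\min\{V_j(z),1\}\ge q\tau_j/(2z)$. Integrating and using (6),
$$\sum_{j\text{ light}}q\tau_j\le\frac{18}{\ln(K/H)}=\varepsilon^2. \tag{7}$$

**Step 2: Removing very high values.** Let $v'_j=\min\{v_j,\max\{\tau_j,H\}\}$. We claim that
$$\Pi(v)\le\Pi(v')+O(\varepsilon). \tag{8}$$

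Fix a truthful mechanism on $\mathbb R_+^m$ with $\pi\ge0$, and define
$$P_j(v)=v_jx_j(v)-u(v)+u(0,v_{-j}).$$
For fixed $v_{-j}$, the pair $(x_j,P_j)$ is a truthful mechanism for item $j$ alone. By Myerson's payment formula, $P_j(v)=\int_0^{x_j(v)}\psi(y)\,dy$, where $\psi(y)=\inf\{t:x_j(t,v_{-j})>y\}$. Thus each layer $y$ of the item is sold at the posted price $\psi(y)$. On the event $Q_j<\theta$, a layer earns at most
$$g_j(\theta):=\sup_{z\le\theta}zV_j(z).$$
In particular, $\mathbb E[P_j;Q_j<\theta]\le g_j(\theta)$.

For heavy $j$, since $\int_q^{Mq}d\theta/\theta=1/\varepsilon$, some $\theta_j\in[q,Mq]$ satisfies
$$\theta_j\,\mathbb E\,P_j(t_j,v_{-j})\le\varepsilon g_j(Mq),\qquad\text{where }t_j=V_j(\theta_j). \tag{9}$$
By (2), $\tau_j\ge t_j\ge\tau_j/(2M)\ge\varepsilon^{-2}$. For light $j$, put $t_j=H$ and $\theta_j=\Pr[v_j>H]\le q$.

Let $A_j=\{Q_j<\theta_j\}$ and $A=\bigcup_jA_j$. By (5),
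$$\sum_j\theta_jt_j\le1,\qquad\sum_jg_j(Mq)\le1,\qquad\Pr[A]\le\sum_j\theta_j\le\varepsilon^2.$$

We first bound the profit on $A$. If $j$ maximizes $s_j$, then $\pi\le P_j-c_j(x_j)+Y$. Distinguishing whether $A_j$ occurs for this $j$ gives
$$\pi\mathbf 1_A\le\sum_jP_j\mathbf 1_{A_j}+\sum_j\big(P_j-c_j(x_j)\big)^+\,\mathbf 1\Big[\bigcup_{l\ne j}A_l\Big]+Y\mathbf 1_A.$$
Given $v_{-j}$, the mean of $(P_j-c_j(x_j))^+$ is at most the optimal profit from item $j$ alone. These profits sum to at most $1$, so the middle sum has mean at most $\varepsilon^2$. The last term has mean at most $4\varepsilon$ by (4).

In the first sum, light items contribute at most $\sum_{j\text{ light}}g_j(q)\le2\varepsilon^2$, by (2) and (7). For heavy $j$, put $\bar x_j=x_j(t_j,v_{-j})$. Bound the layers below $\bar x_j$ by (9) and the layers above it by (2):
$$\mathbb E[P_j;A_j]\le\varepsilon g_j(Mq)+\mathbb E[1-\bar x_j]\cdot\frac{\theta_jt_j}{1-\theta_j}.$$
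Altogether,
$$\mathbb E[\pi;A]\le\sum_{j\text{ heavy}}\theta_jt_j\,\mathbb E[1-\bar x_j]+O(\varepsilon). \tag{10}$$

Now offer $v'$ the same menu, with the option of raising the allocation of any heavy item $j$ at unit price $t_j$. Let $v\wedge t$ be the coordinatewise minimum. No choice gives utility above $u(v\wedge t)+\sum_j(v'_j-t_j)^+$. The buyer attains this by taking the entry of $v\wedge t$ and raising $x_j$ to $1$ for each heavy $j$ for which $A_j$ occurs.

Outside $A$ we have $v\wedge t=v$. If only $A_j$ occurs, then $v\wedge t=(t_j,v_{-j})$. The new expected profit is therefore at least
$$\mathbb E[\pi;A^c]+\sum_{j\text{ heavy}}\theta_jt_j\big(\mathbb E[1-\bar x_j]-\varepsilon^2\big)-Mq\Lambda(c).$$
Since $Mq\Lambda(c)\le M/K\le\varepsilon$, comparison with (10) proves (8).

**Step 3: Revealing rare light values.** Obtain $v^\circ$ from $w$ as follows: whenever a light item has $Q_j\le q$, redraw its quantile uniformly from $(q,1)$.

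Take any truthful mechanism for $v'$. Condition on the set $J$ of light items with $Q_j\le q$, and on their quantiles. The remaining values have the law of $v^\circ_{-J}$, and $(x_{-J},\,p-v'_J\cdot x_J)$ is truthful for them. Its profit is at least $\pi-\sum_{j\in J}v'_j$. Hence
$$\Pi(v')\le\Pi(v^\circ)+\sum_{j\text{ light}}\mathbb E[v'_j;Q_j\le q]. \tag{11}$$

By (7), $\mathbb E\|w-v^\circ\|_1\le\varepsilon^2$. We apply the standard discounting argument (see [CHK07]). In a menu for $v^\circ$, lower each price by $\varepsilon$ times the entry's profit. Suppose that $v^\circ$ chose an entry of profit $\pi$ and $w$ now chooses an entry of original profit $\pi'$. Adding their incentive constraints gives $\varepsilon\pi'\ge\varepsilon\pi-\|w-v^\circ\|_1$. Thus
$$\Pi(w)\ge(1-\varepsilon)\big(\Pi(v^\circ)-\varepsilon\big). \tag{12}$$

**Step 4: Concentration of the excess.** By (2) and (7), $\sum_{j\text{ light}}\Pr[e_j>t]\le2\varepsilon^2/t$ for all $t>0$. Let $\widetilde X=\sum_{j\text{ light}}\min\{e_j,\varepsilon^3\}\le X$. Integrating the tail bound gives $\mathrm{Var}\,\widetilde X\le4\varepsilon^5$. It also shows that the sum in (11) is at most
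$$\varepsilon^2+\mathbb E\widetilde X+2\varepsilon^2\ln(H/\varepsilon^3)=\mathbb E\widetilde X+O(\varepsilon).$$
Take $b=(\mathbb E\widetilde X-\varepsilon)^+$. Chebyshev's inequality gives $\Pr[X<b]\le4\varepsilon^3$. The lemma follows from (8), (11), (12) and $\Pi(v)\le1$. ∎

*Proof of Theorem 3.1.* Take an auction $(x^*,p^*)$ with revenue at least $(1-\varepsilon)\mathrm{OPT}(v)$, and the costs of Lemma 3.2. They satisfy $Kq\sum_i\Lambda(c_i)\le2\,\mathrm{OPT}(w)$. For each buyer, $\mathbb Ep_i^*\le\Pi(v_i;c_i)+\mathbb Ec_i(x_i^*)$. Applying Lemma 3.3 and then Lemma 3.2,
$$(1-O(\varepsilon))\sum_i\mathbb Ep_i^*\le\sum_i\big(\Pi(w_i;c_i)+\mathbb Ec_i(x_i^*)+b_i\big)+O(\varepsilon)\mathrm{OPT}(w)\le(1+O(\varepsilon))\mathrm{OPT}(w)+\sum_ib_i.\qquad∎$$

### 3.2 Truncations of Quasi-MHR Distributions

For quasi-MHR buyers, the excess is negligible at a much larger quantile.

**Lemma 3.4.** *For quasi-MHR buyers and $q\le1/(4n)$, we have $\sum_i\mathbb EX_i\le8nq\cdot\mathrm{OPT}(v)$.*

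*Proof.* Use the quasi-MHR condition twice:
$$\mathbb Ee_{ij}=\int_0^q\big(V_{ij}(z)-\tau_{ij}\big)dz\le\frac{\tau_{ij}}{\ln(1/q)}\int_0^q\ln\frac qz\,dz=\frac{q\tau_{ij}}{\ln(1/q)}\le qV_{ij}\Big(\frac1{4n}\Big).$$
Now sum over $i,j$ and apply (3). ∎

## 4 Revenue Approximation by Replica Auctions

This section converts an auction for an approximate model into an exactly truthful auction for the real buyers. A *model* specifies, for each buyer $i$:

- a random value vector $a_i$, independent across buyers;
- a truthful mechanism $(\hat x_i,\hat p_i)$ with nonnegative prices and menu $\mathcal M_i$, such that the allocations $\hat x_i(a_i)$ are feasible;
- *upgrade prices* $\hat\tau_{ij}\in[0,\infty]$ with $a_{ij}\le\hat\tau_{ij}$, and an *entry fee* $f_i\ge0$.

Let $\eta=\varepsilon^2/n$, and let $N$ be a multiple of $1/\eta$. For $z>0$ put $G_{ij}(z)=\inf\{y\ge0:\Pr[\hat x_{ij}(a_i)>y]\le z\}$, and for $z\le0$ put $G_{ij}(z)=1$. The *capacity* of rank $r\in[N]$ is
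$$\kappa_{ij}(r)=G_{ij}\big((1-\varepsilon)r/N-\eta\big).$$
For a uniformly random rank $r$,
$$L\big((1-\varepsilon)\kappa_{ij}(r);z\big)\le(1-\varepsilon)\int_0^zG_{ij}\big((1-\varepsilon)z'-\eta\big)dz'\le L(\hat x_{ij};z)+\eta.$$
Put $\gamma=(1-\varepsilon)/(1+\varepsilon)^2$. By Lemma 2.2, each item $j$ has a *rank rule*: when the buyers' ranks are independent and uniform, buyer $i$ with rank $r$ wins with probability $\gamma\kappa_{ij}(r)$.

**Definition** (Replica Auction).

1. For each buyer $i$, form a list of $N$ participants. Her bid occupies a uniformly random position, and $N-1$ fresh samples of her values fill the others.
2. An *outcome* gives each participant $\ell$ a vector $y_\ell\in[0,1]^m$ and a base price $\beta_\ell$. An unserved participant has $y_\ell=0$ and $\beta_\ell=0$. A served participant is assigned an entry $(x,p)\in\mathcal M_i$ and has
$$\beta_\ell=(1-\varepsilon)(p+f_i)+\hat\tau_i\cdot(y_\ell-x)^+.$$
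An infinite upgrade price forbids $y_{\ell j}>x_j$. For all $j$ and $r$, the $r$-th largest of the $y_{\ell j}$ must be at most $\kappa_{ij}(r)$.
3. Choose an outcome maximizing $\sum_\ell(v_\ell\cdot y_\ell-\beta_\ell)$. A participant's *charge* is her base price plus her Clarke externality for this objective. For each item, rank the participants by decreasing $y_{\ell j}$. All ties are broken as a function of the list alone.
4. Apply each item's rank rule to the real buyers' ranks. A winner $i$ of rank $r$ keeps item $j$ with probability $y_{ij}/\kappa_{ij}(r)$. Each real buyer pays $\gamma$ times her charge.

To state the guarantee, couple the true values with the model values, independently across buyers. Assume that $v_i=w_i+e_i$ with $e_i\ge0$ and $0\le w_{ij}\le\tau_{ij}<\infty$. Assume also that some items are marked *rare* for buyer $i$, so that:

- each item is rare with probability at most $\eta$;
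- $a_{ij}=\hat\tau_{ij}$ if $j$ is rare, and $e_{ij}=0$ otherwise.

Let $X_i=\sum_je_{ij}$, $\Delta_{ij}=|w_{ij}-a_{ij}|$ and $D=\sum_j\mathbb E\max_i\Delta_{ij}$.

**Theorem 4.1.** *The Replica Auction is truthful. Under the above coupling, its revenue is at least*
$$(1-4\varepsilon)\sum_i\big(\mathbb E\hat p_i+f_i\big)-\frac1\varepsilon\left[3D+\sum_i\mathbb E(f_i-X_i)^++\sum_{i,j}\left(\frac{2\tau_{ij}}{\varepsilon^2N}+\frac{\Pr[e_{ij}>0]}{\eta}\mathrm{Rev}(e_{ij})\right)\right].$$

*Proof.* **Truthfulness.** The set of outcomes does not depend on the bids, and any participant can be removed from an outcome. So Step 3 is a truthful, individually rational VCG mechanism whose charges are at least the base prices.

If a buyer bids truthfully, her list is i.i.d. and independent of her position. Her rank for each item is therefore uniform, and different buyers' ranks are independent.

Now fix buyer $i$'s replicas, position and bid, and let the others be truthful. She receives item $j$ with probability exactly $\gamma y_{ij}$. By additivity, her expected utility is $\gamma$ times her utility in Step 3. This proves truthfulness.

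**A comparison outcome.** Fix buyer $i$ and drop her index. Give every participant an independent copy of the coupled variables, and let $\hat u$ be the utility function of the model mechanism.

Serve every participant with the entry $(\hat x(a),\hat p(a))$. Give her $y^\circ_j=1$ if $j$ is rare, and $y^\circ_j=\hat x_j(a)$ otherwise. For rare $j$,
$$v_j-\hat\tau_j(1-\hat x_j)=e_j+(w_j-a_j)+a_j\hat x_j.$$
Her contribution to the objective is therefore at least
$$\hat u(a)+X-f+\varepsilon(\hat p(a)+f)-\Delta\cdot y^\circ. \tag{13}$$

To meet the capacities, sort the participants for item $j$ by decreasing $y_j^\circ$, placing the rare ones first in decreasing order of $e_j$. If the participant in position $r$ exceeds $\kappa_j(r)$, cut her allocation of $j$ to zero. This lowers the objective by at most $\tau_j+e_j$.

A cut at position $r$ requires $\kappa_j(r)<1$ and at least $r$ participants with $y_j^\circ>\kappa_j(r)$. Each participant satisfies this inequality with probability at most $(1-\varepsilon)r/N$. By the Chernoff bound, the cut has probability at most $e^{-\varepsilon^2r/2}$. So the expected number of cuts on item $j$ is at most $2/\varepsilon^2$.

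The first $\eta N$ positions have capacity $1$. A participant with $e_j=t>0$ is thus cut only if at least $\eta N$ others have $e_j\ge t$. By Markov's inequality, this has probability at most $\Pr[e_j\ge t]/\eta$. The expected loss from cuts on item $j$, per participant, is therefore at most
$$\frac{2\tau_j}{\varepsilon^2N}+\frac{\Pr[e_j>0]}{\eta}\mathrm{Rev}(e_j). \tag{14}$$

**The chosen outcome.** Put $P=p+f$ for a participant served with the entry $(x,p)$, and $P=0$ for an unserved one. Since $a\le\hat\tau$,
$$v\cdot y-\hat\tau\cdot(y-x)^+\le X+\Delta\cdot y+a\cdot x.$$
So each participant, served or not, contributes at most
$$\hat u(a)+X-f+\varepsilon P+\Delta\cdot y+(f-X)^+. \tag{15}$$

The chosen outcome is at least as good as the comparison outcome. Sum (13) and (15) over the participants, cancel the common terms $\hat u(a)+X-f$, and then take expectations. As the real buyer's position is uniform, her $P$ satisfies
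$$\varepsilon\,\mathbb EP\ge\varepsilon(\mathbb E\hat p+f)-\mathbb E[\Delta\cdot(y+y^\circ)]-\mathbb E(f-X)^+-\sum_j(14).$$

Finally, sum over buyers. The auction implements the allocations $\gamma y_i$, and $y_i^\circ/(1+\varepsilon)^2$ is feasible by Lemma 2.2. Hence
$$\sum_i\mathbb E[\Delta_i\cdot(y_i+y_i^\circ)]\le\big(\gamma^{-1}+(1+\varepsilon)^2\big)D\le3D.$$
Buyer $i$ pays at least $\gamma(1-\varepsilon)P_i\ge(1-4\varepsilon)P_i$, which completes the proof. ∎

We will also use the following consequence, a form of the coupling bound of Rubinstein and Weinberg [RW18].

**Corollary 4.2.** *If the pairs $(w_i,a_i)$ are independent across buyers and $w$ is bounded, then*
$$\mathrm{OPT}(w)\ge(1-4\varepsilon)\,\mathrm{OPT}(a)-\frac3\varepsilon\sum_j\mathbb E\max_i|w_{ij}-a_{ij}|.$$

*Proof.* Apply Theorem 4.1 to any auction for $a$, with $v=w$, no fees, no rare items and infinite upgrade prices. Let $N\to\infty$. ∎

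## 5 The Sample Complexity of Revenue Maximization

### 5.1 Asymmetric Buyers

**Theorem 5.1** (Main Theorem). *For every $n$, $m$ and $\varepsilon$, there is a truthful sample-based auction with revenue at least $(1-\varepsilon)\mathrm{OPT}(v)$ that uses*

1. *$n\cdot e^{O(\varepsilon^{-2})}$ samples, if all values are quasi-regular;*
2. *$O(n\varepsilon^{-16})$ samples, if all values are quasi-MHR.*

It suffices to achieve the factor $1-O(\varepsilon)$. Take $q=1/(n\lceil K\varepsilon^{-4}\rceil)$ in the first case and $q=\varepsilon^4/n$ in the second. Put
$$\delta=\varepsilon^4,\qquad k=\delta^{-3},\qquad N=k/q,\qquad s=\varepsilon^{-2}.$$
The auction uses fewer than $2N+s$ samples, in three independent batches.

1. **Learn the capped instance.** Take $N$ samples. Let $\hat\tau_{ij}$ be the $k$-th largest sample of $v_{ij}$. Let $a_{ij}$ follow the empirical distribution capped at $\hat\tau_{ij}$, independently over $i$ and $j$. Compute an optimal auction $(\hat x,\hat p)$ for $a$.
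2. **Learn the fees.** Take $s$ samples. Let $f_i$ be the smallest value of $\widehat X_i=\sum_j(v_{ij}-\hat\tau_{ij})^+$ among them.
3. **Sell.** Run the Replica Auction for this model.

For the analysis, let $\tau,w,e,X$ be as in Section 3, and call $j$ rare for $i$ when $Q_{ij}\le q$. Couple $a_{ij}$ to $v_{ij}$ by taking the $r$-th largest sample, where $r=\max\{\lceil NQ_{ij}\rceil,k\}$. This coupling meets the assumptions of Theorem 4.1.

The next lemma bounds each item's error in expectation, relative to that item's own revenue. No union bound over items is needed.

**Lemma 5.2.** *Averaging over the first batch, both $D$ and $\sum_i\mathbb E|X_i-\widehat X_i|$ are $O(\delta)\cdot\mathrm{OPT}(v)$.*

*Proof.* Fix item $j$ and drop its index. By (3), it suffices to bound its contributions by $O(\delta\rho)$. We may ignore buyers whose value is identically zero.

**One quantile.** Condition on $Q_i=z\le1-\delta q$. Put $\bar z=\max\{z,q\}$, $r=\lceil N\bar z\rceil$ and $h(z)=N\min\{\bar z,1-\bar z\}\ge\delta^{-2}$.

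The $r$-th largest sample is $V_i(Z_r)$, where $Z_r$ is the $r$-th smallest of $N$ uniform variables. Its odds $o(Z_r)$ have the law of $\Gamma_r/\Gamma'_{N+1-r}$, a ratio of independent gamma variables with the indicated shapes. For $l\ge8$, both $\Gamma_l/l$ and $l/\Gamma_l$ are within $O(l^{-1/2})$ of $1$ in $L^4$. Also $o(\bar z)=\frac r{N+1-r}(1+O(1/h(z)))$.

Hence $o(Z_r)/o(\bar z)$ and its reciprocal are within $O(h(z)^{-1/2})$ of $1$ in $L^4$. By (1),
$$\mathbb E[\Delta_i^4\mid Q_i=z]=O\big(V_i(\bar z)^4/h(z)^2\big). \tag{16}$$
In particular, $\|\hat\tau_i-\tau_i\|_4=O(\tau_i/\sqrt k)$.

**The maximum over buyers.** Put $B=5\rho$ and $z_i=\Pr[w_i>B]$. By (3), $\sum_iz_i\le1/2$, and hence $\sum_iz_iV_i(z_i)\le2\rho$. We use
$$\max_i\Delta_i\le\delta B+\sum_i(\Delta_i-\delta B)^+$$
and split the expectation of each summand into three parts.

- *The part $w_i>B$.* Here $\bar z\le z_i$, so $V_i(\bar z)\le2z_iV_i(z_i)/\bar z$ by (2). By (16), this part is at most
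$$O\big(z_iV_i(z_i)\big)\int_0^{z_i}\frac{dz}{\bar z\sqrt{N\bar z}}=O\big(z_iV_i(z_i)/\sqrt k\big).$$
- *The part $w_i\le B$ and $Q_i\le1-\delta q$.* Here $(\Delta_i-\delta B)^+\le\Delta_i^4/(\delta w_i)^3$. By (16), this part is at most
$$O(\tau_i\delta^{-3})\int_0^{1-\delta q}\frac{dz}{h(z)^2}=O\big(q\tau_i\,\delta^{-4}k^{-2}\big).$$
- *The part $Q_i>1-\delta q$.* Here $\Delta_i\le\tau_i+\hat\tau_i$, so this part is $O(\delta q\tau_i)$.

Since $\sum_iq\tau_i\le2\rho$ and $k=\delta^{-3}$, we get $\mathbb E\max_i\Delta_i=O(\delta\rho)$.

**The excess.** The terms $(v_i-\tau_i)^+$ and $(v_i-\hat\tau_i)^+$ differ by at most $|\tau_i-\hat\tau_i|$, and both vanish when $Q_i>\max\{q,Z_k\}$. Since $\|Z_k\|_2=O(q)$, the Cauchy–Schwarz inequality bounds their expected absolute difference by $O(q\tau_i/\sqrt k)$. The sum over buyers is $O(\delta\rho)$. ∎

**Lemma 5.3.** *Let $b_i\ge0$ satisfy $\Pr[X_i<b_i]\le4\varepsilon^3$. Averaging over the first two batches,*
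$$\sum_i\mathbb Ef_i\ge(1-4\varepsilon)\sum_ib_i-O(\varepsilon^2)\mathrm{OPT}(v),\qquad\sum_i\mathbb E(f_i-X_i)^+=O(\varepsilon^2)\mathrm{OPT}(v).$$

*Proof.* Let $f_i^\circ$ be the smallest *true* excess in the second batch. By Lemma 5.2, $\sum_i\mathbb E|f_i-f_i^\circ|=O(s\delta)\mathrm{OPT}(v)=O(\varepsilon^2)\mathrm{OPT}(v)$. So we may work with $f_i^\circ$.

A union bound gives $\Pr[f_i^\circ<b_i]\le4\varepsilon$, which proves the first claim.

For the second, let $F(t)=\Pr[X_i<t]$. Since $F(1-F)^{s-2}\le1/(s-1)$ and $1-F(t)\le\mathrm{Rev}(X_i)/t$,
$$\mathbb E(f_i^\circ-X_i)^+=\int_0^\infty F(1-F)^s\,dt\le\frac1{s-1}\int_0^\infty(1-F)^2\,dt\le\frac{2\,\mathrm{Rev}(X_i)}{s-1}.$$

To bound $\mathrm{Rev}(X_i)$, charge buyer $i$ a fee for the right to buy each item $j$ at price $\tau_{ij}$. This right is worth $X_i$, and she buys only rare items. An item is rare for none of her rivals with probability at least $1/2$, so halving these mechanisms makes them feasible. Thus $\sum_i\mathrm{Rev}(X_i)\le2\,\mathrm{OPT}(v)$. ∎

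*Proof of Theorem 5.1.* For every realization of the first two batches, the auction is truthful by Theorem 4.1.

We bound the bracket in that theorem. By (3), $\sum_{i,j}q\tau_{ij}\le2\,\mathrm{OPT}(v)$. By (2), $\mathrm{Rev}(e_{ij})\le2q\tau_{ij}$. Moreover, $\Pr[e_{ij}>0]\le q\le\varepsilon^2\eta$ and $1/N=q/k$. Together with Lemmas 5.2 and 5.3, these facts show that the bracket has expectation $O(\varepsilon^2)\mathrm{OPT}(v)$.

Corollary 4.2, with the roles of $a$ and $w$ exchanged, gives $\mathrm{OPT}(a)\ge(1-4\varepsilon)\mathrm{OPT}(w)-3D/\varepsilon$. So for any $b_i$ as in Lemma 5.3, the expected revenue is at least
$$(1-8\varepsilon)\Big(\mathrm{OPT}(w)+\sum_ib_i\Big)-O(\varepsilon)\,\mathrm{OPT}(v).$$

For quasi-regular buyers, take the $b_i$ of Theorem 3.1. For quasi-MHR buyers, take $b_i=0$; Corollary 4.2 with $a=v$ and Lemma 3.4 give $\mathrm{OPT}(w)\ge(1-O(\varepsilon))\mathrm{OPT}(v)$. In both cases the revenue is at least $(1-O(\varepsilon))\mathrm{OPT}(v)$, and the number of samples is $O(\varepsilon^{-12}/q)$. ∎

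### 5.2 Symmetric Buyers

Buyers are *symmetric* if $V_{ij}$ does not depend on $i$. Different items may still have different distributions.

**Corollary 5.4.** *For symmetric buyers who see none of the samples, there is a BIC and interim individually rational auction with revenue at least $(1-\varepsilon)\mathrm{OPT}(v)$. It uses $e^{O(\varepsilon^{-2})}$ samples in the quasi-regular case and $O(\varepsilon^{-16})$ samples in the quasi-MHR case.*

*Proof.* Each sample contains $n$ i.i.d. value vectors. Learn one model and one fee for all buyers, and choose a symmetric optimal auction for the model. All buyers then have the same capacities $\kappa_j$. Run a single market with the $n$ bids and $N-n$ replicas in uniformly random order.

Given the list and one buyer's position, the other real buyers occupy a uniformly random set of positions. Let $h(r)$ be the probability that a real buyer of rank $r$ has the best rank among the real buyers. For every $R\le N$,
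$$\frac nN\sum_{r\le R}h(r)\ge1-\Big(1-\frac RN\Big)^n\ge\frac nN\sum_{r\le R}\gamma\kappa_j(r).$$
The first inequality holds because sampling without replacement is more likely to hit the first $R$ ranks. The second is Proposition 2.1.

Thus $h$ weakly majorizes $\gamma\kappa_j$, so some average of permutations of $h$ dominates $\gamma\kappa_j$ coordinatewise. Relabel the ranks by such a random permutation, select the best real buyer, and discard the item with a suitable probability. This gives a rank rule with interim probabilities exactly $\gamma\kappa_j$.

The remaining arguments are unchanged, since Lemmas 5.2 and 5.3 never use independence between different buyers' samples. In total, $O(N)$ value vectors, or $O(N/n)$ samples, are used. ∎

## 6 Lower Bounds for Regular Buyers

### 6.1 Dependence on the Number of Buyers

A linear lower bound for one item is known when the learned auction is truthful for every realization of the samples [GHZ19]. Our model allows more auctions, so we include a short proof in the style of [CR14].

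**Theorem 6.1.** *There is a constant $\varepsilon_0>0$ such that, for $n\ge2$ regular buyers and one item, no truthful auction with at most $n$ samples guarantees a $(1-\varepsilon_0)$-approximation.*

**Example 6.2.** Each buyer is independently of type A or B with equal probability. Type B has $V(z)=2/(nz)$. Type A agrees with B for $z\ge1/n$, and has $V(z)=1+1/(nz)$ for $z<1/n$. Both revenue curves $R(z)=zV(z)$ are concave. The virtual value $R'(z)$ is $1$ for a type-A value above $2$, and $0$ otherwise.

*Proof of Theorem 6.1.* By Myerson's identity, the revenue of any BIC auction is at most $\sum_iR_i(0^+)$ plus the probability that the winner has virtual value $1$. The optimum equals $\sum_iR_i(0^+)$ plus the probability that some buyer has virtual value $1$. It is at most $3$.

With constant probability, exactly two buyers have values above $2$, both values are at most $3$, and neither buyer has a sample above $2$. On $[2,3]$, the density ratio of A to B is $v^2/(2(v-1)^2)\in[1,2]$. Given all bids and samples, each of the two buyers is therefore of type A independently with probability in $[1/2,2/3]$.

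Whatever the auction does, it then misses an available virtual value of $1$ with probability at least $1/6$. Its expected loss is a positive constant. ∎

### 6.2 Dependence on the Accuracy

**Theorem 6.3.** *For every sufficiently small $\varepsilon$, there is an $m$ for which every truthful $(1-\varepsilon)$-approximation for one buyer and $m$ regular items needs $\exp(\Omega(\varepsilon^{-1/222}))$ samples.*

In the hard instance, a small hidden set of items causes almost all the variation in the buyer's total value. An informed seller bundles these items separately. An uninformed seller must discount more heavily, because a failed sale puts all her revenue at risk.

**Example 6.4.** For large $L$, put
$$T=e^L,\qquad\theta=L^{-220},\qquad m=\lceil LT/\theta\rceil,\qquad\sigma=T\sqrt L.$$
Each item is independently *long* with probability $\theta$, and *short* otherwise. Let $\Pr[Y_j>t]=1/(1+t)$ for $t\ge0$. A long item has value $L+\min\{Y_j,T\}$, and a short item has value $L+\min\{Y_j,\sqrt T\}$. Each revenue curve is the minimum of two affine functions, so both distributions are regular.

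We use two standard inequalities for a sum $S$ of independent variables $\xi_j$.

- If $\xi_j\ge0$ and $\sum_j\mathbb E\xi_j^2\le d^2$, then $\Pr[S<\mathbb ES-td]\le e^{-t^2/2}$ [M03].
- There are absolute constants $t_0,c_0>0$ with the following property. If $|\xi_j-\mathbb E\xi_j|\le T$, $\mathrm{Var}\,S=d^2$ and $t_0\le t\le c_0d/T$, then $\Pr[S<\mathbb ES-td]\ge e^{-t^2}$. This is Kolmogorov's converse inequality [LT91, Lemma 8.1].

*Proof of Theorem 6.3.* Let $S=\sum_jv_j$ and $W=\mathbb ES\le3mL$, where the expectation includes the random choice of instance. We use throughout that $\mathbb E\min\{Y_j,t\}=\ln(1+t)$ and $t/2\le\mathbb E\min\{Y_j,t\}^2\le2t$ for $t\ge1$.

**The informed seller.** She sells the long items as one bundle and the short items as another. If there are $m'$ long items, she prices their bundle $2\sqrt{\ln L}\cdot\sqrt{2Tm'}$ below its mean. By the first inequality, it remains unsold with probability at most $L^{-2}$. Since $\mathbb Em'\le LT+1$, the expected loss relative to its value is at most $4\sigma\sqrt{\ln L}+o(\sigma)$.

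She prices the short bundle $2\sqrt L\cdot(2\sqrt T\,m)^{1/2}=o(\sigma)$ below its mean. It remains unsold with probability at most $T^{-2}$. Hence
$$\mathbb E\,\mathrm{OPT}\ge W-5\sigma\sqrt{\ln L}. \tag{17}$$

**The uninformed seller.** Suppose that she has at most $T^{1/4}$ samples. Call an item *exposed* if one of its samples is at least $L+\sqrt T$. With probability $1-o(1)$, at least $m/2$ items are unexposed. Condition on such samples and on the buyer's values for the exposed items.

The unexposed values are then i.i.d. from the original mixture. They satisfy
$$\mathbb E(v_j-L)^2\le3\theta T,\qquad\mathrm{Var}\,S\ge\frac m2\cdot\frac{\theta T}3\ge\frac{\sigma^2}6.$$

The auction is now a truthful mechanism $(x,p)$ with utility $u$. Let $\ell=\sum_jv_j(1-x_j)$ be the unallocated value. The loss relative to welfare is $\Delta=\mathbb E[S-p]=\mathbb E[u+\ell]$. Suppose, for a contradiction, that $\Delta\le6\sigma\sqrt{\ln L}$.

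Let $h=S-u$, and let $v^{(j)}$ be $v$ with coordinate $j$ replaced by an independent copy $v_j'$. By truthfulness,
$$h(v^{(j)})-h(v)\le(v_j'-v_j)(1-x_j(v))\le(v_j'-L)(1-x_j(v)).$$
The Efron–Stein inequality gives
$$\mathrm{Var}\,h\le\sum_j\mathbb E\Big[\big((h(v^{(j)})-h(v))^+\big)^2\Big]\le3\theta T\cdot\frac{\mathbb E\ell}{L}\le\theta\sigma^2.$$

Since $u\ge0$ and $\mathbb Eu\le\Delta$, we have $S-\mathbb ES\ge h-\mathbb Eh-\Delta$. By Chebyshev's inequality,
$$\Pr[S<\mathbb ES-\Delta-\sigma]\le\theta.$$
On the other hand, apply Kolmogorov's inequality with $t=\sqrt6\,(6\sqrt{\ln L}+1)$. It shows that the same probability is at least $L^{-216-o(1)}>\theta$, a contradiction.

The loss $S-p$ is always nonnegative, so the expected revenue is at most $W-(6-o(1))\sigma\sqrt{\ln L}$. By (17), this falls short of $\mathbb E\,\mathrm{OPT}$ by at least $\sigma$. Since $\mathbb E\,\mathrm{OPT}\le W\le4L^{221.5}\sigma$, some instance has relative loss greater than $L^{-222}$. Taking $L=\varepsilon^{-1/222}$ completes the proof. ∎

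## 7 Conclusions and Future Directions

For quasi-regular additive buyers and any fixed small $\varepsilon$, the sample complexity of revenue maximization is $\Theta(n)$, whatever the number of items. Quasi-regularity plays two roles. It turns errors in quantiles into multiplicative errors in values, and it ensures that the unobserved tails either concentrate or can be sold at lower prices.

Several questions remain. First, our exponents of $\varepsilon$ are not tight, and in particular the gap between Theorems 5.1 and 6.3 is open. Second, we do not know whether exact truthfulness is possible with a sample size independent of $m$ when all samples are public. Finally, our rank construction relies on additivity. It would be interesting to identify the valuation classes for which the number of items is irrelevant to learning.

## References

- [B91] K. Border. Implementation of reduced form auctions: A geometric approach. *Econometrica*, 1991.
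- [BCD20] J. Brustle, Y. Cai, C. Daskalakis. Multi-item mechanisms without item-independence: Learnability via robustness. *EC*, 2020.
- [BGN17] M. Babaioff, Y. Gonczarowski, N. Nisan. The menu-size complexity of revenue approximation. *STOC*, 2017.
- [BILW20] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. *JACM*, 2020.
- [CD17] Y. Cai, C. Daskalakis. Learning multi-item auctions with (or without) samples. *FOCS*, 2017.
- [CH13] Y. Cai, Z. Huang. Simple and nearly optimal multi-item auctions. *SODA*, 2013.
- [CHK07] S. Chawla, J. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. *EC*, 2007.
- [CKM13] Y.-K. Che, J. Kim, K. Mierendorff. Generalized reduced-form auctions: A network-flow approach. *Econometrica*, 2013.
- [COVZ21] Y. Cai, A. Oikonomou, G. Velegkas, M. Zhao. An efficient ε-BIC to BIC transformation and its application to black-box reduction in revenue maximization. *SODA*, 2021.
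- [CR14] R. Cole, T. Roughgarden. The sample complexity of revenue maximization. *STOC*, 2014.
- [DHKN17] S. Dughmi, J. Hartline, R. Kleinberg, R. Niazadeh. Bernoulli factories and black-box reductions in mechanism design. *STOC*, 2017.
- [DHN14] S. Dughmi, L. Han, N. Nisan. Sampling and representation complexity of revenue maximization. *WINE*, 2014.
- [DHP16] N. Devanur, Z. Huang, C.-A. Psomas. The sample complexity of auctions with side information. *STOC*, 2016.
- [DW12] C. Daskalakis, S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. *EC*, 2012.
- [F53] K. Fan. Minimax theorems. *PNAS*, 1953.
- [FJ24] Y. Feng, Y. Jin. Beyond regularity: Simple versus optimal mechanisms, revisited. arXiv, November 2024.
- [GHTZ21] C. Guo, Z. Huang, Z. G. Tang, X. Zhang. Generalizing complex hypotheses on product distributions: Auctions, prophet inequalities, and Pandora's problem. *COLT*, 2021.
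- [GHZ19] C. Guo, Z. Huang, X. Zhang. Settling the sample complexity of single-parameter revenue maximization. *STOC*, 2019.
- [GK16] K. Goldner, A. Karlin. A prior-independent revenue-maximizing auction for multiple additive bidders. *WINE*, 2016.
- [GW21] Y. Gonczarowski, S. M. Weinberg. The sample complexity of up-to-ε multi-dimensional revenue maximization. *JACM*, 2021.
- [H26] Y. Huang. A Bulow–Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973.
- [HKM11] J. Hartline, R. Kleinberg, A. Malekian. Bayesian incentive compatibility via matchings. *SODA*, 2011.
- [HMR18] Z. Huang, Y. Mansour, T. Roughgarden. Making the most of your samples. *SICOMP*, 2018.
- [HN17] S. Hart, N. Nisan. Approximate revenue maximization with multiple items. *JET*, 2017.
- [HR14] J. Hartline, T. Roughgarden. Optimal platform design. arXiv, 2014.
- [HT19] J. Hartline, S. Taggart. Sample complexity for non-truthful mechanisms. *EC*, 2019.
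- [KMSSW19] P. Kothari, D. Mohan, A. Schvartzman, S. Singla, S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. *FOCS*, 2019.
- [LSX26] T. Lin, Y. Shi, H. Xie. Computing near-optimal auctions with linear-size menus. arXiv:2612.30903.
- [LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
- [LY13] X. Li, A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. *PNAS*, 2013.
- [M03] A. Maurer. A bound on the deviation probability for sums of non-negative random variables. *JIPAM*, 2003.
- [M81] R. Myerson. Optimal auction design. *Mathematics of Operations Research*, 1981.
- [MR16] J. Morgenstern, T. Roughgarden. Learning simple auctions. *COLT*, 2016.
- [RW18] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. *ACM TEAC*, 2018.
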